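\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\eG}{\varepsilon_\Gamma}

\title{Torsion in the homotopy groups of $\Diff_\partial(D^d)$ via $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

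\begin{document}

\maketitle

\begin{abstract}
We show that infinitely many homotopy groups of $\Diff_\partial(D^d)$ contain $p$-torsion, for every $d \geq 4$ and every prime $p$. In particular, the four-dimensional Smale conjecture, which Watanabe disproved rationally, also fails on torsion at every prime. The result follows from a criterion which applies equally to pseudoisotopy groups and to moduli spaces of positive scalar curvature metrics. For $p \geq 23$ we construct an element of order $p$ in $\pi_{3+2j(p-1)}(\Diff_\partial(D^4))$ for every $j \geq 1$.
\end{abstract}

\section{Introduction}

Write $\Diff_\partial(D^d)$ for the group of diffeomorphisms of the $d$-disc which are the identity near the boundary. There is a homotopy equivalence $\Diff(S^d) \simeq O(d+1) \times \Diff_\partial(D^d)$, and the \emph{Smale conjecture} in dimension $d$ asserts that the second factor is contractible. This is true for $d \leq 3$ \cite{Smale,Hatcher}. In dimension four it was disproved by Watanabe \cite{Wat18,Wat21}, who found nonzero rational homotopy groups. His invariants are integrals of differential forms, and they vanish on elements of finite order. This leaves open the corresponding question about torsion: for which primes $p$ do the homotopy groups of $\Diff_\partial(D^4)$ contain $p$-torsion? We will see that they do so for every $p$, in the following strong sense.

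\begin{definition}
Let $p$ be a prime. A pointed space $Y$ has \emph{persistent $p$-torsion} if $\pi_i(Y)$ contains an element of order $p$ for infinitely many $i$.
\end{definition}

McGibbon and Neisendorfer \cite{MN}, proving a conjecture of Serre, showed that a simply connected finite complex has persistent $p$-torsion whenever its reduced mod $p$ homology is nonzero. Their theorem needs a bound on the homological dimension, which is not available for diffeomorphism groups.

For $d \geq 5$ much is known about the rational homotopy groups of $\Diff_\partial(D^d)$; see the survey \cite{RW}. Torsion has been found in high dimensions by comparison with the groups of homotopy spheres, for instance by Burghelea and Lashof \cite{BL}. In this way Crowley, Schick and Steimle \cite{CSS} obtain persistent $2$-torsion for each $d \geq 6$. These arguments use smoothing theory, which is not available when $d=4$. Work on torsion in that dimension has concentrated on $2$-torsion in $\pi_0$ \cite{GayHartman,GabaiHartman}. We know of no earlier example of odd torsion in any homotopy group of $\Diff_\partial(D^4)$, or of any torsion in positive degree.

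Our main theorem treats all primes and all dimensions $d \geq 4$ together.

\begin{theorem} \label{main}
Let $d \geq 4$ and let $p$ be any prime. Then $\Diff_\partial(D^d)$ has persistent $p$-torsion. More precisely, $\pi_{5d-17+2j(p-1)}(\Diff_\partial(D^d))$ contains an element of order $p$ for infinitely many $j$.
\end{theorem}

This is a special case of a criterion whose hypothesis is purely rational. Let $\A_k$ be the vector space spanned by connected trivalent graphs with $2k$ vertices, modulo the IHX relation and sign relations which depend on the parity of $d$. When $m=k(d-3)$ exceeds $d$, Kontsevich's configuration space integrals \cite{Kontsevich} define a homomorphism
$$Z: \pi_m(B\Diff_\partial(D^d)) \to \A_k \otimes \R.$$
The definitions are recalled in Section \ref{integrals}.

\begin{theorem} \label{criterion}
Let $d \geq 4$, and suppose that $m=k(d-3)>d$. Let $Y \to B\Diff_\partial(D^d)$ be a map of pointed spaces such that the composite
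$$\pi_m(Y) \to \pi_m(B\Diff_\partial(D^d)) \xrightarrow{Z} \A_k \otimes \R$$
is nonzero. Then, for every prime $p$, the group $\pi_{m-1+2j(p-1)}(Y)$ contains an element of order $p$ for infinitely many $j$.
\end{theorem}

Watanabe's theorem says that the image of $Z$ spans $\A_k \otimes \R$, and $\A_5 \neq 0$ for both parities of $d$. Theorem \ref{main} is therefore the case $k=5$, $Y=B\Diff_\partial(D^d)$. In Section \ref{applications} we deduce that the following spaces also have persistent $p$-torsion for all $p$ and all $d \geq 4$:
\begin{itemize}
\item the homogeneous space $\Diff(S^d)/O(d+1)$ (Example \ref{spheres});
\item the group $\Diff_\partial(M)$, for any nonempty compact $d$-manifold $M$ which embeds in $D^d$ (Example \ref{submanifolds});
\item the group of pseudoisotopies of $D^d$ (Example \ref{pseudoisotopies});
\item the moduli space of positive scalar curvature metrics on $D^d$ (Example \ref{psc}).
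\end{itemize}

The proof of Theorem \ref{criterion} does not say which values of $j$ occur. In dimension four, and away from small primes, we can construct the classes directly.

\begin{theorem} \label{explicit}
Let $d=4$, let $k \geq 5$ be such that $\A_k \neq 0$, and let $p>4k+1$ be prime. Let $s \geq 1$ satisfy $2s+2 \leq k$. Then $\pi_{k-2+2j(p-1)}(\Diff_\partial(D^4))$ contains an element of order $p^s$ for every positive multiple $j$ of $p^{s-1}$. In particular, if $p \geq 23$, then $\pi_{3+2j(p-1)}(\Diff_\partial(D^4))$ contains an element of order $p$ for every $j \geq 1$.
\end{theorem}

The method comes from Boyde's work on the homotopy groups of suspensions \cite{Boyde}, which builds on that of Selick \cite{Selick83}. Boyde composes classes of infinite order with Gray's elements of the homotopy groups of spheres, and detects the composites by the $e$-invariant. The detection takes place in a finite stage of the James construction, where the eigenvalues of the Adams operations can be controlled. Some finiteness of this kind is essential: every homotopy class of $BU$ is seen by $K$-theory, and yet $\pi_*(BU)$ is torsion-free.

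Our main step is to make a finite complex play the same role for diffeomorphisms. We use it to refine $Z$ to a map with values in $QS^{m-1}=\Omega^\infty \Sigma^\infty S^{m-1}$ (Theorem \ref{stableLift}). The classes of Theorem \ref{explicit} are then composites of Watanabe's classes with Gray's. For Theorem \ref{criterion} we have no control over the divisibility of Watanabe's classes, and we apply the eigenvalue argument to complex projective spaces instead.

The finite complex is not new. It was introduced by Chen \cite{Chen}, following Kuperberg and Thurston \cite{KT}, in order to define Kontsevich's classes in integral cohomology, and the cancellation of boundary faces on which it rests is Kontsevich's. For spaces of knots, Koytcheff \cite{Koytcheff} has given a stable homotopy version of configuration space integrals by a Pontryagin--Thom construction. We do not know whether $\Diff_\partial(D^d)$ is $p$-hyperbolic, that is, whether its $p$-torsion grows exponentially, as it does for the suspensions in \cite{Boyde}.

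Section \ref{applications} contains the applications. Sections \ref{prelims} and \ref{integrals} collect what we need from homotopy theory and from the theory of configuration space integrals, respectively. The refinement of $Z$ is constructed in Section \ref{sectionMain}, which begins with an outline. Theorems \ref{criterion} and \ref{explicit} are proved in Sections \ref{proofCriterion} and \ref{proofExplicit}, which are independent of each other.

\section{Applications} \label{applications}

\subsection{Spheres and submanifolds of discs}

\begin{example} \label{spheres}
The space $\Diff(S^d)/O(d+1)$ is homotopy equivalent to $\Diff_\partial(D^d)$. Hence, for $d \geq 4$ and every prime $p$, the cokernel of the split injection $\pi_i(O(d+1)) \to \pi_i(\Diff(S^d))$ contains $p$-torsion for infinitely many $i$. These torsion classes are supported in a disc, so the Alexander trick shows that they are trivial as families of homeomorphisms.
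\end{example}

\begin{example} \label{submanifolds}
Let $M$ be a nonempty compact $d$-manifold in the interior of $D^d$, and choose a small round disc in the interior of $M$. Extension by the identity gives maps $\Diff_\partial(D^d) \to \Diff_\partial(M) \to \Diff_\partial(D^d)$, whose composite is a weak equivalence by rescaling. So $\Diff_\partial(M)$ has persistent $p$-torsion for all $p$ when $d \geq 4$. This applies to $S^1 \times D^3$ and $S^2 \times D^2$.
\end{example}

\subsection{Pseudoisotopies and positive scalar curvature}

Watanabe proves his theorem by evaluating $Z$ on bundles constructed by surgery on graphs. Theorem \ref{criterion}, with $k=5$, therefore applies to any space to which these bundles lift rationally.

\begin{example} \label{pseudoisotopies}
Let $\mathcal{C}(D^d)$ be the group of diffeomorphisms of $D^d \times [0,1]$ which fix a neighbourhood of $D^d \times \{0\} \cup S^{d-1} \times [0,1]$. Restriction to $D^d \times \{1\}$ gives a map $B\mathcal{C}(D^d) \to B\Diff_\partial(D^d)$. Botvinnik and Watanabe \cite{BW} show that, for $d \geq 4$, the graph surgery classes lie in its image on homotopy groups. Thus $\mathcal{C}(D^d)$ has persistent $p$-torsion for all $p$.
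\end{example}

\begin{example} \label{psc}
Consider the positive scalar curvature metrics on $D^d$ which, near the boundary, are the product of the round metric with an interval. Let $\mathcal{M}^{\mathrm{psc}}_\partial(D^d)$ be the quotient of this space by the free action of $\Diff_\partial(D^d)$. It is also shown in \cite{BW} that, for $d \geq 4$, the graph surgery classes lift rationally along $\mathcal{M}^{\mathrm{psc}}_\partial(D^d) \to B\Diff_\partial(D^d)$. Thus $\mathcal{M}^{\mathrm{psc}}_\partial(D^d)$ has persistent $p$-torsion for all $p$.
\end{example}

\subsection{Explicit degrees and orders}

\begin{example}
Theorem \ref{explicit} with $k=5$ gives an element of order $23$ in $\pi_{47}(\Diff_\partial(D^4))$. It also shows that, for each $p \geq 23$, the degrees containing $p$-torsion have lower density at least $\frac{1}{2(p-1)}$. With $k=9$ it gives an element of order $p^3$ in $\pi_{7+2j(p-1)}(\Diff_\partial(D^4))$ whenever $p \geq 41$ and $j$ is a positive multiple of $p^2$.
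\end{example}

\section{Preliminary results} \label{prelims}

Given a prime $p$, we write $q=2(p-1)$. Square brackets denote pointed homotopy classes.

\subsection{Spaces built from loop spaces of spheres}

\begin{definition}
A pointed space $X$ is \emph{built from} $F_1, \dots, F_a$ if, up to weak equivalence, there is a tower of fibrations $X=X_a \to \dots \to X_0=*$ whose fibres over the basepoints are the $F_i$, in some order.
\end{definition}

The spaces to which we apply this definition will be built from iterated loop spaces of spheres. We need an exponent for groups of maps into them which does not depend on the source.

\begin{lemma} \label{exponent}
Let $A$ be a connected finite complex, let $l \geq 1$, and let $s \geq \max(2l-1,3)$. Then $[\Sigma^s A,S^l]$ is a finite abelian group, and for each prime $p$ its $p$-primary part is annihilated by $p^{3l}$.
\end{lemma}

\begin{proof}
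We may assume that all cells of $\Sigma^s A$ other than the basepoint have dimension at least $2l$. The homotopy groups of $S^l$ are finite in these dimensions, which gives finiteness.

Now localize at $p$. The exponent theorems of James and Toda, in the form given in \cite[Chapter 5]{Neisendorfer}, say that the $p^2$-th power map of $\Omega^3 S^{2a+1}$ factors through the looped double suspension $\Omega S^{2a-1} \to \Omega^3 S^{2a+1}$. By induction, the $p^{2a}$-th power map of $\Omega^{2a+1}S^{2a+1}$ factors through $\Omega S^1 \simeq \Z$. So $p^{2a}$ annihilates $[\Sigma^t A,S^{2a+1}]_{(p)}$ whenever $t \geq 2a+1$. This deals with odd $l$. For even $l$, apply it to the two ends of the $p$-local fibration $S^{l-1} \to \Omega S^l \to \Omega S^{2l-1}$.
\end{proof}

\subsection{Adams operations and the $e$-invariant}

The eigenvalue argument will be used in the following classical form (compare \cite{AT}).

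\begin{lemma} \label{codegree}
If a stable map $\CP^t \to S^2$ has degree $\delta$ on the bottom cell, then $t$ divides $\delta$.
\end{lemma}

\begin{proof}
Write $K^0(\CP^t)=\Z[x]/(x^{t+1})$, where $1+x$ is the class of the Hopf bundle. The generator of $\widetilde{K}^0(S^2)$ pulls back to a class $y \equiv \delta x$ modulo $x^2$, and $\psi^2 y=2y$. The classes $\log(1+x)^i$, for $1 \leq i \leq t$, form a basis of $\widetilde{K}^0(\CP^t) \otimes \Q$, and they are eigenvectors of $\psi^2$ with distinct eigenvalues $2^i$. Hence $y=\delta \log(1+x)$. The coefficient of $x^t$ in $y$ is $\pm \delta/t$, and this must be an integer.
\end{proof}

We write $e$ for Adams' complex $e$-invariant \cite{Adams}, which is a homomorphism from each odd stable stem to $\Q/\Z$.

\begin{theorem}[\cite{Gray}] \label{gray}
Let $p$ be odd, let $s \geq 1$, and let $j$ be a positive multiple of $p^{s-1}$. Then $\pi_{2s+qj}(S^{2s+1})$ contains a $p$-primary element whose $e$-invariant has order $p^s$. \qed
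\end{theorem}

We also need to know that certain spaces cannot carry these $e$-invariants. Let $p$ be odd, and let $P^r(p^a)=S^{r-1} \cup_{p^a} e^r$. For $r \geq 2a+3$ there is an Adams map $v: P^{r+D}(p^a) \to P^r(p^a)$, with $D=qp^{a-1}$, which induces an isomorphism on $K$-theory \cite{Adams,Davis}. Precomposing with its suspensions, define
$$v^{-1}\pi_r(X;\Z/p^a)=\operatorname*{colim}_i\, [P^{r+iD}(p^a),X].$$
This functor takes fibre sequences to exact sequences.

\begin{theorem}[\cite{Thompson}] \label{thompson}
The group $v^{-1}\pi_r(S^3;\Z/p^a)$ vanishes unless $r-3$ is congruent to $0$, $-1$ or $-2$ modulo $q$. \qed
\end{theorem}

Thompson computes these groups with mod $p$ coefficients. The general case follows by induction on $a$, because the group in question is $[P^r(p^a),\Phi S^3]$, where $\Phi S^3$ is a spectrum independent of $r$ and $a$ \cite[Theorem 1.1]{Kuhn}.

\begin{lemma} \label{eVanishes}
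Let $p$ be odd, and let $X$ be built from $\Omega^{i_1}S^3, \dots, \Omega^{i_a}S^3$. Let $n \geq 2$, and suppose that none of the numbers $n+i_b-3$ is congruent to $0$, $-1$ or $-2$ modulo $q$. Let $r=n+qj \geq 2a+3$, with $j \geq 1$. Then $e(h_* y)=0$ for every map $h: X \to QS^n$ and every $p$-primary $y \in \pi_{r-1}(X)$.
\end{lemma}

\begin{proof}
The groups $\pi_{r-1}(\Omega^{i_b}S^3)$ are finite, and their $p$-primary parts are annihilated by $p$ \cite{Selick78}. So $p^a y=0$, and $y$ extends to a map $\tilde{y}: P^r(p^a) \to X$. By Theorem \ref{thompson},
$$v^{-1}\pi_r(\Omega^{i_b}S^3;\Z/p^a)=v^{-1}\pi_{r+i_b}(S^3;\Z/p^a)=0$$
for each $b$, and exactness gives $v^{-1}\pi_r(X;\Z/p^a)=0$. Thus $\tilde{y}$ becomes null after composing with an iterate of $v$. Since $v$ is a $K$-theory isomorphism, the stable map $P^r(p^a) \to S^n$ adjoint to $h \circ \tilde{y}$ induces zero on $K$-theory. By \cite[Proposition 12.3]{Adams}, this induced map, regarded as an element of $\Z/p^a$, is $\pm p^a e(h_* y)$. Hence $e(h_* y)=0$ in $\Q/\Z$.
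\end{proof}

\section{Configuration space integrals} \label{integrals}

Nothing in this section is new; a detailed account is in \cite[Section 2]{Wat21}. Fix $d \geq 4$ and $k \geq 2$, and put
$$m=k(d-3), \qquad n=m-1, \qquad N=3k(d-1)=m+2kd.$$
We abbreviate $\Diff_\partial(D^d)$ to $G$, and let it act on $\R^d$ and on $S^d=\R^d \cup \{\infty\}$ by extending by the identity.

\subsection{Configuration spaces and framings} \label{faces}

Let $C_\ell$ be the Fulton--MacPherson--Axelrod--Singer compactification of the space of $\ell$ distinct labelled points in $S^d \setminus \{\infty\}$. It is a compact oriented manifold with corners, of dimension $\ell d$. The group $G$ acts on it, and the maps which forget points are smooth and equivariant. In Sinha's description \cite{Sinha}, $C_\ell$ is the closure of the graph of a semialgebraic map, recording directions and ratios of distances. It follows that $C_\ell$, its faces, and the forgetful maps are semialgebraic. The open faces of codimension one are of two kinds.

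\begin{itemize}
\item For $\Lambda \subset \{1, \dots, \ell\}$ with $|\Lambda| \geq 2$ there is a \emph{collision face}. A point of it consists of a configuration in which the points of $\Lambda$ have merged to a single point $x \in \R^d$, together with an \emph{infinitesimal configuration} $(y_i)_{i \in \Lambda}$ of distinct points of $T_x \R^d$, taken modulo translation and positive dilation.
\item For nonempty $\Lambda \subset \{1, \dots, \ell\}$ there is a \emph{face at infinity}. A point of it consists of a configuration of the remaining points, together with distinct points $(y_i)_{i \in \Lambda}$ of $\R^d \setminus \{0\}$, taken modulo positive dilation. It is the limit as $t \to \infty$ of configurations with $x_i=t y_i$ for $i \in \Lambda$.
\end{itemize}

The Gauss map $(x_1,x_2) \mapsto (x_2-x_1)/|x_2-x_1|$ extends to a smooth map $\varphi_0: C_2 \to S^{d-1}$. On a face at infinity it depends only on the $y_i$. It is \emph{odd}, meaning that it changes sign when the two points are exchanged.

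A \emph{framing} is a continuous family of linear isomorphisms $\tau_x: T_x \R^d \to \R^d$ which is the standard one, $\tau_0$, outside $D^d$. Framings form a $G$-space $\Fr \simeq \Omega^d SO(d)$, and $BG^{\mathrm{fr}}=EG \times_G \Fr$ classifies framed disc bundles. A framing $\tau$ determines an odd map
$$\partial_\tau: \partial C_2 \to S^{d-1},$$
which equals $\varphi_0$ on the faces at infinity, and is the direction of $\tau_x(y_2-y_1)$ on the collision face. For $g \in G$ we have $\partial_{g\tau} \circ g=\partial_\tau$.

\subsection{Graphs and Watanabe's theorem}

By a \emph{graph} we will mean a connected trivalent graph without loops, whose vertex set is $\{1, \dots, 2k\}$, and whose edges are directed and numbered from $1$ to $3k$. Multiple edges are allowed. The space $\A_k$ is the $\Q$-vector space spanned by these graphs, subject to the following relations.
\begin{enumerate}
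\item[(R1)] Exchanging the labels of two vertices, or reversing an edge, multiplies a graph by $(-1)^d$. Exchanging the numbers of two edges multiplies it by $(-1)^{d-1}$.
\item[(R2)] Suppose that two vertices are joined by exactly one edge. There are six ways to attach their four other half-edges to them, two to each, keeping all numbers and directions. The six resulting graphs sum to zero.
\end{enumerate}
Given (R1), relation (R2) is twice the IHX relation. A \emph{weight system} is a linear map $w: \A_k \to \Q$ which takes integer values on graphs.

For odd $d$, the weight system of the Lie algebra $\mathfrak{sl}_2$ shows that $\A_k \neq 0$ for every $k$ \cite{BarNatan}. For even $d$, graphs with multiple edges vanish by (R1), and the computations of Bar-Natan and McKay \cite{BM}, tabulated in \cite[Section 2.2]{Wat21}, give $\dim \A_2=\dim \A_5=\dim \A_9=1$.

A graph $\Gamma$ determines a smooth equivariant map
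$$\eG: C_{2k} \to C_2^{3k},$$
whose $i$-th component records the source and target of the $i$-th edge.

Let $\xi$ be a smooth framed $G$-bundle over $S^m$. For a $G$-space $X$, write $X(\xi)$ for the total space of the associated bundle with fibre $X$. Let $\vol$ be the rotation-invariant form of volume one on $S^{d-1}$. A \emph{propagator} is a closed $(d-1)$-form $\omega$ on $C_2(\xi)$ which restricts to $\partial_\tau^* \vol$ on the boundary, and which is multiplied by $(-1)^d$ when the two points are exchanged. Write $\omega_\Gamma=\eG^*(\omega \times \dots \times \omega)$, an $N$-form on the $N$-manifold $C_{2k}(\xi)$, and set
\begin{equation} \label{Zdef}
Z(\xi)=\frac{1}{2^{3k}(2k)!(3k)!} \sum_\Gamma [\Gamma] \int_{C_{2k}(\xi)} \omega_\Gamma \ \in \A_k \otimes \R.
\end{equation}
Kontsevich \cite{Kontsevich} showed that this is independent of $\omega$. It defines a homomorphism $Z$ on $\pi_m(BG^{\mathrm{fr}})$.

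\begin{theorem}[Watanabe] \label{watanabe} Let $d \geq 4$ and $k \geq 2$.
\begin{enumerate}
\item The image of $Z$ spans $\A_k \otimes \R$ (\cite{Wat09} for odd $d$, and \cite{Wat18,Wat21} for even $d$; see also \cite[Theorem 1.1]{BW}).
\item If $d$ is even and $\Gamma$ has no multiple edges, then some $\zeta \in \pi_m(BG^{\mathrm{fr}})$ has $Z(\zeta)=\pm[\Gamma]$ \cite[Theorem 3.10]{Wat21}. \qed
\end{enumerate}
\end{theorem}

The factor $2^{3k}$ does not appear in \cite{Wat21}, where the sum runs over undirected graphs. Part (2) will be needed only for Theorem \ref{explicit}.

If $m>d$, then $\pi_m(\Fr)$ and $\pi_{m-1}(\Fr)$ are finite, so $\pi_m(BG^{\mathrm{fr}}) \to \pi_m(BG)$ is a rational isomorphism. Hence $Z$ factors uniquely through $\pi_m(BG)$, giving the homomorphism which appears in Theorem \ref{criterion}.

\section{Main construction} \label{sectionMain}

From now on we assume that $m>d$, so that $n \geq 4$. We will construct a homotopy fibre sequence and a map
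\begin{equation} \label{sequence}
\Omega \X \to \Gh \to G \to \X, \qquad \kappa: \Gh \to QS^n,
\end{equation}
with the following properties.
\begin{itemize}
\item The space $\X$ is built from finitely many iterated loop spaces of spheres, so that Section \ref{prelims} controls the difference between $\Gh$ and $G$.
\item On a given element of $\pi_n(\Gh)$, the degree of $\kappa$ is a nonzero multiple of the Kontsevich invariant, evaluated on a given weight system.
\end{itemize}

The space $\Gh$, defined in Subsection \ref{propagating}, describes bundles whose propagator is pulled back along a map to $S^{d-1}$. For such a bundle, the integrals in \eqref{Zdef} compute the degree of a map to $S^N$. Subsections \ref{finiteComplex} and \ref{cancellation} show that this map is defined on a bundle of finite complexes, and that its degree is a homotopy invariant. In Subsection \ref{stabilising} we stabilize it to obtain $\kappa$.

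\subsection{Propagating maps} \label{propagating}

\begin{definition}
A \emph{propagating map} for a framing $\tau$ is a continuous odd map $\varphi: C_2 \to S^{d-1}$ which extends $\partial_\tau$. Let $\X$ be the space of pairs $(\tau,\varphi)$, with basepoint $x_0=(\tau_0,\varphi_0)$ and with the action $g(\tau,\varphi)=(g\tau,\varphi \circ g^{-1})$. Let $\F \subset \X$ be the subspace on which $\tau=\tau_0$.
\end{definition}

\begin{lemma} \label{structure}
There is a fibre sequence $\F \to \X \to \Fr$. The space $\F$ is built from the $\Omega^i S^{d-1}$ with $d+1 \leq i \leq 2d$, and $\Fr$ is built from the $\Omega^d S^l$ with $1 \leq l \leq d-1$. When $d=4$, the space $\X$ is also built from the six spaces $\Omega^i S^3$ with $i=4,4,5,6,7,8$.
\end{lemma}

\begin{proof}
Exchanging the two points is a free involution of $C_2$, since $\varphi_0$ is odd. Let $B$ be the quotient. Odd maps $C_2 \to S^{d-1}$ are sections of an $S^{d-1}$-bundle over $B$, and restriction of sections to $\partial B$ is a fibration. The map $\X \to \Fr$ is its pullback along $\tau \mapsto \partial_\tau$, and $\F$ is the space of sections with prescribed boundary values.

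The midpoint of two points, their distance and the line through them identify the interior of $B$ with $\R^{d+1} \times \R P^{d-1}$. Compact manifolds with homeomorphic interiors are homotopy equivalent as pairs, so $(B,\partial B) \simeq (D^{d+1},S^d) \times \R P^{d-1}$. This pair has one relative cell in each dimension from $d+1$ to $2d$. Restricting sections to its skeleta gives the tower for $\F$.

The tower for $\Fr$ is obtained by applying $\Omega^d$ to the fibrations $S^l \to SO(d)/SO(l) \to SO(d)/SO(l+1)$. When $d=4$ we may use instead that $SO(4)$ is doubly covered by $S^3 \times S^3$.
\end{proof}

\begin{corollary} \label{Xexponent}
There is a constant $c$, depending only on $d$, with the following property. For every connected finite complex $A$, the group $[\Sigma^{n-2}A,\X]$ is finite, and for every prime $p$ its $p$-primary part is annihilated by $p^c$. In particular, $\pi_i(\X)$ is finite for $i \geq n-1$.
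\end{corollary}

\begin{proof}
By Lemma \ref{structure}, $\X$ is built from $2d-1$ spaces $\Omega^i S^l$ with $i \geq d$ and $l \leq d-1$. For these, $n-2+i \geq 2d-2 \geq \max(2l-1,3)$. Apply Lemma \ref{exponent} to each of them, and use the exact sequences of the tower.
\end{proof}

Let $\Gh$ be the homotopy fibre of the orbit map $G \to \X$, $g \mapsto gx_0$. A point of $\Gh$ is a pair $(g,\gamma)$, where $\gamma$ is a path from $x_0$ to $gx_0$. This gives the fibre sequence in \eqref{sequence}. Equivalently, $\Gh$ is the loop space of $EG \times_G \X$. The latter fibres over $BG^{\mathrm{fr}}$ with fibre $\F$, so there is an exact sequence
\begin{equation} \label{framedSequence}
\pi_n(\Gh) \to \pi_m(BG^{\mathrm{fr}}) \to \pi_n(\F).
\end{equation}
For $\xi \in \pi_n(\Gh)$, we write $Z(\xi)$ for the invariant of its image in $\pi_m(BG^{\mathrm{fr}})$.

\begin{construction} \label{clutching}
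Let $\xi \in \pi_n(\Gh)$ be represented by a family $(g_z,\gamma_z)$, for $z \in S^n$. The corresponding bundle over $S^m=D^m/S^n$, also denoted $\xi$, is given by
$$X(\xi)=(D^m \times X) \sqcup X \,/\, (z,g_z x) \sim x \qquad (z \in S^n,\ x \in X).$$
Regard $D^m$ as the cone on $S^n$. The paths $\gamma_z$ then define a map $D^m \to \X$, and hence a section of $\X(\xi)$. Such a section is a framing of $\xi$ together with a map $\varphi: C_2(\xi) \to S^{d-1}$ which is a propagating map on each fibre.

After a homotopy we may assume that the bundle and its framing are smooth, with the framing standard near $\partial D^d$. By smooth approximation relative to the boundary, applied to $\varphi$ as a section of a sphere bundle, we may then assume that $\varphi$ is smooth. In this case $\varphi^* \vol$ is a propagator.
\end{construction}

\subsection{A finite complex} \label{finiteComplex}

Call a face of $C_{2k}$ \emph{exceptional} if it is a face at infinity, or the face on which all $2k$ points collide. Following Chen \cite{Chen}, let
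$$W=\bigcup_\Gamma \eG(C_{2k}) \subset C_2^{3k},$$
and let $W' \subset W$ be the union of the images of the closed exceptional faces under all of the $\eG$. Both sets are $G$-invariant. They are compact and semialgebraic, of dimension at most $2kd$, so the pair $(W,W')$ can be triangulated \cite[Theorem 9.2.1]{BCR}. Therefore $W/W'$ is a finite complex of dimension at most $2kd$, on which $G$ acts by pointed homeomorphisms.

Let $T=(S^{d-1})^{3k}$, a closed manifold of dimension $N$. A propagating map $\varphi$ gives a map $\varphi^{3k}: C_2^{3k} \to T$.

\begin{lemma} \label{small}
There is a closed semialgebraic subset $T' \subset T$, of dimension at most $N-2$, which contains $\varphi^{3k}(W')$ for every $(\tau,\varphi) \in \X$.
\end{lemma}

\begin{proof}
Finite unions and closures do not increase the dimension of semialgebraic sets. It is therefore enough to consider one graph $\Gamma$ and one open exceptional face.

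On the face where all points collide, $\varphi^{3k} \circ \eG$ records the directions of the edges of $\Gamma$ in the configuration $(\tau_x y_i)$ in $\R^d$. Configurations modulo translation and dilation form a space of dimension $2kd-d-1 \leq N-2$. Its image under the map recording these directions is semialgebraic, and does not depend on $(\tau,\varphi)$.

Now consider the face at infinity indexed by $\Lambda$, and let $b \geq 3|\Lambda|/2$ be the number of edges which meet $\Lambda$. The corresponding $b$ components of $\varphi^{3k} \circ \eG$ are given by $\varphi_0$. They depend only on $(y_i)_{i \in \Lambda}$ modulo dilation, which varies in a space of dimension $d|\Lambda|-1$. So the face is mapped into a fixed semialgebraic set of codimension at least
\[ b(d-1)-d|\Lambda|+1 \geq \tfrac{1}{2}(d-3)|\Lambda|+1>1. \qedhere \]
\end{proof}

Choose a smooth map $\chi: T \to S^N$ of degree one which sends a neighbourhood of $T'$ to the basepoint. Let
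$$M=\mathrm{Map}_*(W/W',S^N),$$
with $g \in G$ acting by precomposition with $g^{-1}$. Since $N-2kd=m$, the space $M$ is $(m-1)$-connected. By Lemma \ref{small}, we have an equivariant map
$$\sigma: \X \to M, \qquad \sigma(\tau,\varphi)=\chi \circ \varphi^{3k}|_W.$$

\subsection{Cancellation of faces} \label{cancellation}

Fix a weight system $w$, and a smooth bundle $\xi$ as in Construction \ref{clutching}. The next lemma is Kontsevich's argument for the invariance of $Z$. We give the proof because we need it for arbitrary forms, and not only for products of propagators. A topological version appears in \cite{Chen}.

\begin{lemma} \label{stokes}
Let $\eta$ be an $(N-1)$-form defined on a neighbourhood of $W(\xi)$ in $C_2^{3k}(\xi)$. Then
$$\sum_\Gamma w(\Gamma) \int_{C_{2k}(\xi)} \eG^* d\eta=\sum_\Gamma w(\Gamma) \sum_{S \textup{ exceptional}} \int_{S(\xi)} \eG^* \eta.$$
\end{lemma}

\begin{proof}
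Let $S$ be the collision face of a proper subset $\Lambda$ of the vertices. By Stokes' theorem it suffices to prove that $\sum_\Gamma w(\Gamma) \int_{S(\xi)} \eG^* \eta=0$.

Write $\Gamma_\Lambda$ for the subgraph of $\Gamma$ spanned by $\Lambda$. The restriction of $\eG$ to $S$ depends only on the merged configuration and on the directions of the edges of $\Gamma_\Lambda$ in the infinitesimal configuration $(y_i)$. We divide the graphs into three classes, and show that each class contributes zero.

CASE 1 ($\Gamma_\Lambda$ is disconnected, or $|\Lambda| \geq 3$ and $\Gamma_\Lambda$ has a univalent vertex): In the first situation, translate one component of $\Gamma_\Lambda$ in a generic direction, keeping the others fixed. In the second, slide the univalent vertex along its edge. Either motion gives a nonzero tangent vector to $S$ which is killed by the derivative of $\eG$. Since $S(\xi)$ has dimension $N-1$, the form $\eG^* \eta$ vanishes on it.

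CASE 2 (Case 1 does not hold, and $\Gamma_\Lambda$ has a bivalent vertex): Let $u$ be the bivalent vertex with least label. Let its edges in $\Gamma_\Lambda$ join it to $u_1$ and $u_2$, which may be equal. Define $\iota$ by replacing $y_u$ with $y_{u_1}+y_{u_2}-y_u$. This formula commutes with affine maps, so $\iota$ is an involution of an open subset of full measure in $S(\xi)$. As a linear map of $(\R^d)^\Lambda$ it has determinant $(-1)^d$ and fixes the diagonal. It therefore multiplies the orientation of $S(\xi)$ by $(-1)^d$.

After applying $\iota$, the vector from $u_2$ to $u$ equals the original vector from $u$ to $u_1$, and likewise with $u_1$ and $u_2$ exchanged. Let $\Gamma'$ be obtained from $\Gamma$ by exchanging the numbers of these two edges, and directing them so that each number points towards $u$ in $\Gamma'$ exactly when it points away from $u$ in $\Gamma$. Then $\varepsilon_{\Gamma'} \circ \iota=\eG$ on $S(\xi)$. Either both of the underlying edges have been reversed or neither has, so $w(\Gamma')=(-1)^{d-1}w(\Gamma)$ by (R1). Hence
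$$w(\Gamma') \int_{S(\xi)} \varepsilon_{\Gamma'}^* \eta=-w(\Gamma) \int_{S(\xi)} \eG^* \eta.$$
The assignment $\Gamma \mapsto \Gamma'$ is an involution of this class of graphs, so their contributions sum to zero.

CASE 3 (all other graphs): Since $\Gamma$ is connected and $\Lambda$ is proper, some vertex has valence less than three in $\Gamma_\Lambda$. As Cases 1 and 2 do not hold, this vertex is univalent and $|\Lambda|=2$. So $\Gamma_\Lambda$ is a single edge. Such graphs fall into sets of six, as in (R2), and the six maps $\eG$ agree on $S(\xi)$. Their contributions cancel by (R2).
\end{proof}

\begin{corollary} \label{degree}
There is a linear map $J: H^N(W(\xi),W'(\xi);\R) \to \R$ with the following properties, where $\mu \in H^N(S^N;\R)$ is the integral generator.
\begin{enumerate}
\item For every map $F: (W(\xi),W'(\xi)) \to (S^N,*)$, the number $J(F^* \mu)$ is an integer.
\item For $F_\xi=\chi \circ \varphi^{3k}$, we have $J(F_\xi^* \mu)=2^{3k}(2k)!(3k)! \, w(Z(\xi))$.
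\end{enumerate}
\end{corollary}

\begin{proof}
The spaces $W(\xi)$ and $W'(\xi)$ are compact and locally contractible. By the de Rham theorem, their relative cohomology is computed by the germs along $W(\xi)$ of smooth forms on $C_2^{3k}(\xi)$ which vanish near $W'(\xi)$. For a closed $N$-form $\theta$ of this kind, put
$$J[\theta]=\sum_\Gamma w(\Gamma) \int_{C_{2k}(\xi)} \eG^* \theta.$$
This is well defined by Lemma \ref{stokes}, because the exceptional faces map to $W'(\xi)$.

For (1), we may assume after a homotopy that $F$ extends to a smooth map on a neighbourhood of $W(\xi)$, and is constant near $W'(\xi)$. By Sard's theorem there is a point of $S^N \setminus \{*\}$ which, for every $\Gamma$, is a regular value of $F \circ \eG$ and is not in the image of $\partial C_{2k}(\xi)$. Represent $\mu$ by a form supported in a sufficiently small ball about this point. Each integral is then a signed count of preimages.

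For (2), let $\mu$ also denote a representing form. Since $\chi$ has degree one, $\chi^* \mu=\vol \times \dots \times \vol+d\beta$ for some $(N-1)$-form $\beta$ on $T$. By \eqref{Zdef}, applied to the propagator $\varphi^* \vol$, the first term contributes the stated value. Lemma \ref{stokes} expresses the contribution of $d\beta$ in terms of integrals of $(\varphi^{3k} \circ \eG)^* \beta$ over exceptional faces. On such a face, $\varphi^{3k} \circ \eG$ takes values in $T'$, so its rank is everywhere at most $N-2$. These integrals therefore vanish.
\end{proof}

\subsection{A stable refinement of the Kontsevich invariant} \label{stabilising}

\begin{theorem} \label{stableLift}
Let $\xi \in \pi_n(\Gh)$, and let $w$ be a weight system. There are a map $\kappa: \Gh \to QS^n$ and a nonzero integer $u$, with no prime factor greater than $kd+1$, such that
$$\kappa_*(\xi)=u \cdot w(Z(\xi)) \quad \textup{in } \pi_n(QS^n)=\Z.$$
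\end{theorem}

\begin{proof}
Since $M$ is connected, we may choose a path $\lambda$ from the constant map to $\sigma(x_0)$. The constant map is fixed by $G$, so $g\lambda$ is a path from the constant map to $\sigma(gx_0)$. Concatenation of paths therefore defines a map
$$\kappa_0: \Gh \to \Omega M, \qquad \kappa_0(g,\gamma)=\lambda \cdot (\sigma \circ \gamma) \cdot (g\lambda)^{-1}.$$
The space $\Omega M$ is simply connected, so we need not distinguish between free and pointed homotopy classes of maps into it.

We first evaluate $\kappa_0$ on $\xi$. In Construction \ref{clutching}, collapsing $W'(\xi)$ and the fibre over the basepoint gives a map
$$\rho: (W(\xi),W'(\xi)) \to (S^m \wedge W/W',*).$$
For $f \in \pi_m(M)=[S^m \wedge W/W',S^N]$, put $I(f)=J(\rho^* f^* \mu)$. This is additive in $f$, so by Corollary \ref{degree}(1) it defines a homomorphism $I: \pi_m(M) \to \Z$.

On the fibre over the basepoint, $F_\xi$ is $\sigma(x_0)$. Over the ray in $D^m$ ending at $z \in S^n$, it is the path $\sigma \circ \gamma_z$. Deform $F_\xi$ on the fibre over the basepoint to the constant map, along $\lambda^{-1}$, and extend the deformation using a collar of $S^n$. Because of the gluing by $g_z$, this appends the path $(g_z \lambda)^{-1}$ to the ray ending at $z$. The result is $f \circ \rho$, where $f: (D^m,S^n) \to (M,*)$ is given on that ray by $(\sigma \circ \gamma_z) \cdot (g_z \lambda)^{-1}$. Inserting the fixed path $\lambda$ at the start of every ray does not change the class of $f$. So $f$ is $\pm (\kappa_0)_* \xi$ under the identification $\pi_n(\Omega M)=\pi_m(M)$, and Corollary \ref{degree}(2) gives
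\begin{equation} \label{evaluation}
I((\kappa_0)_* \xi)=\pm 2^{3k}(2k)!(3k)! \, w(Z(\xi)).
\end{equation}

We now stabilize. Let $E$ be the spectrum of stable maps from $W/W'$ to $S^N$. By Spanier--Whitehead duality, $E$ is a finite spectrum with cells in dimensions from $m$ to $N$. The Freudenthal and Hurewicz theorems show that the natural map $M \to \Omega^\infty E$ induces isomorphisms $\pi_m(M) \cong \pi_m(E) \cong H_m(E)$. Thus $I$ is induced by a map from the $(m+1)$-skeleton of $E$ to $S^m$.

The obstructions to extending over the higher skeleta are cochains with values in the finite stable stems $\pi_i^S$, for $1 \leq i \leq N-m-1=2kd-1$. Each is removed by multiplying the map by the order of $\pi_i^S$. We obtain a map $h: E \to S^m$ which induces $bI$ on $\pi_m$, where $b$ is the product of these orders. The group $\pi_i^S$ has no $p$-torsion for $i<2p-3$, so every prime factor of $b$ is at most $kd+1$.

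Let $\kappa$ be the composite
$$\Gh \xrightarrow{\kappa_0} \Omega M \to \Omega \Omega^\infty E \xrightarrow{\Omega \Omega^\infty h} \Omega QS^m \simeq QS^n.$$
By \eqref{evaluation} the required formula holds with $u=\pm 2^{3k}(2k)!(3k)! \, b$. Since $3k \leq kd+1$, this integer has no prime factor greater than $kd+1$.
\end{proof}

\section{Proof of Theorem \ref{criterion}} \label{proofCriterion}

In the absence of torsion, a homotopy class extends over suspended projective spaces of any size, at a bounded cost in powers of $p$. We prove this first, and then show that it contradicts Lemma \ref{codegree}. Write $A_t=\Sigma^{n-2}\CP^t$, a complex with bottom cell $S^n$.

\begin{lemma} \label{extension}
Let $Y$ be a pointed space and $p$ a prime. Suppose that $\pi_{n-1+qj}(\Omega Y)$ contains an element of order $p$ for only finitely many $j$. Then for each $y \in \pi_n(\Omega Y)$ there is an integer $a \geq 0$ with the following property. For every $t \geq 1$, there is an integer $u_t$ prime to $p$ such that $u_t p^a y$ extends to a map $A_t \to \Omega Y$.
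\end{lemma}

\begin{proof}
Let $L$ be the $p$-localization of the identity component of $\Omega Y$. It is a connected $H$-space. By the splitting of $\Sigma \CP^\infty_{(p)}$ in \cite{MNT}, the $p$-localization of $\Sigma^{n-2}\CP^\infty$ has a wedge summand $R$ which contains the bottom cell, and which has one $p$-local cell in each dimension $n+qj$, for $j \geq 0$. When $p=2$, $R$ is the whole space.

We extend a multiple of $y$ over $R$ one cell at a time. The obstruction to extending over the cell of dimension $n+qj$ lies in $\pi_{n-1+qj}(L)$. It factors through a complex of smaller dimension, so its Hurewicz image is zero. The rational Hurewicz map of a connected $H$-space is injective \cite[Appendix]{MM}, so the obstruction is a torsion element. Composing with a $p$-power map of $L$ therefore removes it. By hypothesis, this is necessary for only finitely many $j$. We obtain a map $R \to L$, and hence a map $\Sigma^{n-2}\CP^\infty \to L$, which extends $p^a y$ for some $a$.

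Since $A_t$ is a finite complex and a double suspension, $[A_t,L]=[A_t,\Omega Y] \otimes \Z_{(p)}$. So, after multiplication by an integer prime to $p$, the restriction of our map to $A_t$ comes from a map to $\Omega Y$. On $S^n$, this map agrees with the corresponding multiple of $p^a y$ up to torsion of order prime to $p$. One more multiplication removes the difference.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Looping the given map, we obtain a map $\Omega Y \to G$. Choose $y \in \pi_n(\Omega Y)=\pi_m(Y)$ on which $Z$ is nonzero. The group $\pi_n(\X)$ is finite by Corollary \ref{Xexponent}, so after replacing $y$ by a nonzero multiple we may assume that its image in $\pi_n(G)$ lifts to some $\xi \in \pi_n(\Gh)$. Choose a weight system with $w(Z(\xi)) \neq 0$. Theorem \ref{stableLift} gives a map $\kappa: \Gh \to QS^n$ such that $\delta=\kappa_*(\xi)$ is a nonzero integer.

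Suppose that the theorem fails at the prime $p$. Since $\pi_{m-1+qj}(Y)=\pi_{n-1+qj}(\Omega Y)$, Lemma \ref{extension} applies. For each $t$ we obtain a class $f_t \in [A_t,G]$ whose restriction to $S^n$ is the image of $u_t p^a \xi$. Consider the exact sequence of abelian groups
$$[A_t,\Gh] \to [A_t,G] \to [A_t,\X].$$
By Corollary \ref{Xexponent}, the last group is annihilated by $u'_t p^c$, where $u'_t$ is prime to $p$ and $c$ is independent of $t$. So $u'_t p^c f_t$ lifts to a map $\hat{f}_t: A_t \to \Gh$.

The restriction of $\hat{f}_t$ to $S^n$ differs from $u_t u'_t p^{a+c} \xi$ by an element of the image of $\pi_n(\Omega \X)$. This group is finite, so $\kappa_*$ vanishes on its image. Thus $\kappa \circ \hat{f}_t$ is adjoint to a stable map $\CP^t \to S^2$ of degree $u_t u'_t p^{a+c} \delta$ on the bottom cell. By Lemma \ref{codegree}, this degree is divisible by $t$. Taking $t$ to be a power of $p$, we find that every power of $p$ divides $p^{a+c}\delta$. This contradicts $\delta \neq 0$.
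\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $k=5$, so that $m=5d-15>d$. Since $\A_5 \neq 0$, Theorem \ref{watanabe}(1) shows that the identity map of $BG$ satisfies the hypothesis of Theorem \ref{criterion}. It remains only to note that $\pi_{m-1+qj}(BG)=\pi_{5d-17+qj}(G)$.
\end{proof}

\section{Proof of Theorem \ref{explicit}} \label{proofExplicit}

In this section $d=4$, so that $m=k$ and $n=k-1$. We assume that $k \geq 5$, that $\A_k \neq 0$, and that $p>4k+1$.

\begin{lemma} \label{unit}
There are a class $\xi \in \pi_n(\Gh)$ and a map $\kappa: \Gh \to QS^n$ such that $\kappa_*(\xi)$ is prime to $p$.
\end{lemma}

\begin{proof}
Scale a nonzero weight system $w$ so that its values on graphs generate $\Z$, and choose $\Gamma$ with $w(\Gamma)$ prime to $p$. Since $[\Gamma] \neq 0$, this graph has no multiple edges. Theorem \ref{watanabe}(2) gives $\zeta \in \pi_m(BG^{\mathrm{fr}})$ with $w(Z(\zeta))=\pm w(\Gamma)$.

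By Lemma \ref{structure}, the order of $\pi_n(\F)$ divides the product of the orders of the finite groups $\pi_{k-1+i}(S^3)$, for $5 \leq i \leq 8$. The first $p$-torsion in $\pi_*(S^3)$ occurs in degree $2p>k+7$, so this order is prime to $p$. By \eqref{framedSequence}, the product of $\zeta$ with an integer prime to $p$ lifts to a class $\xi \in \pi_n(\Gh)$. Now apply Theorem \ref{stableLift}, noting that $p>kd+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
Take $\xi$ and $\kappa$ as in Lemma \ref{unit}. Let $\delta=\kappa_*(\xi)$, and let $\bar{\xi}$ be the image of $\xi$ in $\pi_n(G)$. Let $j$ be a positive multiple of $p^{s-1}$, and put $r=n+qj$. Since $2s+1 \leq n$, we may suspend the class of Theorem \ref{gray} to obtain a $p$-primary class $\alpha \in \pi_{r-1}(S^n)$ whose $e$-invariant has order $p^s$. The composite
$$\bar{\xi} \circ \alpha \in \pi_{r-1}(G)=\pi_{k-2+qj}(G)$$
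is $p$-primary. We will show that $p^{s-1}(\bar{\xi} \circ \alpha) \neq 0$, so that some multiple of this composite has order exactly $p^s$.

Suppose otherwise. By \eqref{sequence}, the class $\xi \circ (p^{s-1}\alpha)$ is then the image of some $y \in \pi_{r-1}(\Omega \X)$. This group is finite, so we may replace $y$ by its $p$-primary component. Let $h$ be the composite of $\Omega \X \to \Gh$ with $\kappa$. Then $h_* y$ is the stable class of $\delta p^{s-1}\alpha$, and therefore
$$e(h_* y)=\delta p^{s-1} e(\alpha) \neq 0.$$

On the other hand, Lemma \ref{structure} shows that $\Omega \X$ is built from six spaces $\Omega^i S^3$ with $5 \leq i \leq 9$. The numbers $n+i-3$ lie between $k+1$ and $k+5$. Since $q>8k>k+7$, none of them is congruent to $0$, $-1$ or $-2$ modulo $q$. Also $r>q>15$. Lemma \ref{eVanishes}, with $a=6$, now gives $e(h_* y)=0$, which is a contradiction.

The last assertion of the theorem is the case $k=5$, $s=1$.
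\end{proof}

\end{document}
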